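\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainassu}{Main Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{The Approach to Thermal Equilibrium of an Adiabatic Piston\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a flat piston of mass $M$ that separates two ideal gases, with $N$ particles in all, inside a long closed tube. The tube has a chaotic cross-section and two baffles, of arbitrarily small area, near each end. The dynamics are Newtonian and all collisions are elastic. We prove that the system approaches thermal equilibrium from initial states far from equilibrium, in a number of crossing times that does not depend on $N$. With probability at least $1-e^{-N}$, at most times the piston is near its equilibrium position, the gases have nearly equal densities, and their axial velocities are nearly Maxwellian with a common temperature. The error tends to zero with $1/M$, uniformly in large $N$. Every recollision is taken into account, and molecular chaos is derived from the dynamics. The proof combines a bound on the entropy produced forward and backward in time with a balance law that controls the recollisions.
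\end{abstract}

\section{Introduction}

Does a mechanical system reach thermal equilibrium on a macroscopic time scale, no matter how many particles it has? Ergodic theory does not address this question, because it fixes the number of particles and lets time tend to infinity. Kinetic theory takes the limits in the right order, but it assumes that particles about to collide are uncorrelated. In a closed container, where the same particles meet again and again, this assumption is the main difficulty. We give an affirmative answer for a model of the adiabatic piston.

Sections~\ref{sct:piston} and~\ref{sct:heuristic} describe the problem and the physical picture. Section~\ref{sct:result} states the theorem, and Section~\ref{sct:prep} reduces it to the study of time intervals on which little entropy is produced. Molecular chaos on such intervals is proved in Section~\ref{sct:chaos}, and the proof is completed in Section~\ref{sct:proof}.

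\subsection{The adiabatic piston}\label{sct:piston}

A heavy wall without internal structure divides an isolated container into two parts. Each part holds a gas with its own pressure and temperature, and the wall is released. Thermodynamics does not predict where it comes to rest~\cite{Ca63,Lie99}. The accepted picture is that the pressures equalize first, after which the small vibrations of the piston carry heat from one gas to the other until the temperatures agree. For ideal gases the piston must also make the velocities Maxwellian, since the particles have no other way to exchange energy. This picture is supported by simulations~\cite{CL02} and by kinetic equations in which molecular chaos is assumed~\cite{GP99,GPL03,Kha19}.

The published rigorous results for closed containers stop before heat begins to flow. Wright~\cite{Wri07}, following Neishtadt and Sinai~\cite{NS04}, fixed the number of particles and proved that a piston of mass $M\to\infty$ oscillates periodically for times of order $M^{1/2}$. Chernov, Lebowitz and Sinai~\cite{CLS02} treated a macroscopic number of particles, with a velocity cutoff and nearly balanced pressures. They followed the motion for as long as each particle hits the piston at most twice. In infinite containers, where particles are not sent back by the walls, more is known~\cite{Hol71,DGL81,Che03}, but there the temperatures of the reservoirs never change. Chernov and Lebowitz~\cite[Section 5]{CL02} pointed out that ergodicity would not settle the matter, and asked how the time needed to reach equilibrium depends on the size of the system.

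Our main result, Theorem~\ref{thm:main}, concerns the end of the whole process. The piston is heavy but its mass is fixed, the number of particles tends to infinity, and the initial pressures and temperatures need not be close. We show that the temperatures equalize within a bounded number of crossing times. We know of no published result of this kind for a deterministic piston.

Our container differs from a plain cylinder in having four small plates, parallel to the piston, which we call baffles. They change the time a particle needs to return to the piston. They change neither its energy nor its speed along the axis. If the piston is clamped, the distribution of axial speeds therefore stays the same forever, and so all of the thermalization is due to the piston.

Several ingredients of the proof are borrowed. Bounding the total entropy production by the initial entropy, and deducing superexponential estimates from this, is the method of Guo, Papanicolaou and Varadhan~\cite{GPV88} and of Kipnis, Olla and Varadhan~\cite{KOV89}. Entropy methods were applied to Hamiltonian systems with added noise in~\cite{OVY93}. Lemma~\ref{lem:twosided} is a weak form of a theorem of Ahlswede and G\'acs~\cite{AG76}, and Lemma~\ref{lem:averaging} is related to velocity averaging~\cite{GLPS88}. We prove both directly. The new steps are the derivation of molecular chaos along the actual path of the piston, Proposition~\ref{prop:chaos}, and the control of recollisions by Equation~\eqref{eq:speed}.

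\subsection{Physical motivation for the result}\label{sct:heuristic}

Suppose that steady streams of unit mass particles fall on the two faces of the piston, with speed densities $g_1(s)$ and $g_2(s)$. Suppose also that each particle arrives independently of the piston's velocity $V$, collides once, and leaves. For large $M$, the variable $W=M^{1/2}V$ is then close to an Ornstein--Uhlenbeck process~\cite{Hol71,DGL81}. If the pressures balance, its variance $\theta$ satisfies
\begin{equation}\label{eq:heur1}
  \int s^3(g_1+g_2)\,ds=2\theta\int s\,(g_1+g_2)\,ds .
\end{equation}
A collision changes the speed of a particle by about $\mp2M^{-1/2}W-2s/M$, so the speeds diffuse. The streams can remain steady only if the flux of this diffusion vanishes, that is, if
\begin{equation}\label{eq:heur2}
  \theta g_i'(s)+s\,g_i(s)=0,\qquad i=1,2 .
\end{equation}
Hence both gases are Maxwellian at the temperature $\theta$.

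Three things must be justified: that the streams become steady, that they arrive independently of the piston, and that repeated collisions are harmless. The first two will follow from one observation. A baffle destroys information about the position of a particle, and the initial state holds only $\mathcal O(N)$ information. At most times, then, there must be almost nothing for the baffles to destroy. The third rests on the fact that a repeated collision can only increase the speed at which a particle leaves. In a steady state this gain is limited by the loss $2s/M$ due to the recoil of the piston.

\section{Statement of the main result}\label{sct:result}

\subsection{Description of the model}

Let $\mathcal P\subset\R^2$ be a compact, connected billiard table with piecewise $\mathcal C^3$ boundary. Denote its unit speed billiard flow by $\varphi_t$ and its Liouville probability measure by $\mathrm m$.

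\begin{mainassu}
The flow $\varphi_t$ is mixing of all orders. That is, for any measurable sets $A_1,\dots,A_n$,
\[
  \mathrm m\Bigl(\bigcap_k\varphi_{-t_k}A_k\Bigr)\to\prod_k\mathrm m(A_k)
  \quad\text{as}\quad\min_k(t_{k+1}-t_k)\to\infty .
\]
\end{mainassu}

\noindent Every K-flow has this property~\cite{CFS82}. Thus $\mathcal P$ may be a Bunimovich stadium or a Sinai table~\cite{Bun79,Sin70,CM06}.

Fix a region $\mathcal B\subset\mathcal P$ with piecewise smooth boundary that occupies a fraction $q\in(0,1)$ of the area of $\mathcal P$. Fix also small numbers $0<b'<b$ with $b'/b$ irrational. The container is the tube $[0,L]\times\mathcal P$ together with the four baffles
\[
  \{xL\}\times\mathcal B,\qquad x=b',\ b,\ 1-b,\ 1-b' .
\]
We call $(\mathcal P,\mathcal B,b',b)$ the \emph{shape} of the container. A flat piston with cross-section $\mathcal P$ and mass $M\ge1$ slides between the two middle baffles. There are $n_1$ point particles of unit mass on its left and $n_2$ on its right, and $N=n_1+n_2$. The particles do not interact with each other, and all collisions are elastic. As usual, we disregard the null set of orbits that meet a singularity.

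We measure both time and axial position in units of $L$. This leaves velocities unchanged, and a unit of time is about the time a particle needs to cross the container. Let $Q$ and $V$ be the position and velocity of the piston, and let $x_j$ and $v_j$ be the axial position and velocity of the $j$th particle. At a collision with the piston,
\begin{equation}\label{eq:collision}
  V^+=V+\eps(v-V),\qquad v^+=v-M\eps(v-V),\qquad \eps=\frac2{M+1}.
\end{equation}
The transverse motion of each particle is a billiard orbit in $\mathcal P$, unaffected by the piston and the baffles. As in the box of~\cite{CLS02}, only the axial velocities can thermalize.

Let $\mathbf P$ be the Gibbs measure of the full system at unit temperature. It is invariant under the flow.

\begin{defn}
Let $K\ge2$. An initial distribution $P$ is \emph{$K$-admissible} if $n_1,n_2\ge N/K$ and $P\le K^N\mathbf P$.
\end{defn}

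For example, let $(Q,V)$ be uniform in a square of side $e^{-N}$ about $(Q_0,0)$. Given $Q$, let the particles be independent and uniform in their compartments, with Maxwellian velocities at any two temperatures. We may choose the unit of velocity so that both temperatures are at most $1$. If $n_1/N$ stays away from $0$ and $1$, this distribution is $K$-admissible with $K$ independent of $L$, of the shape, and of $N\ge N_0(M)$. The same holds for any one-particle densities bounded by a multiple of a Maxwellian.

\subsection{The main result}

The macroscopic state of the gases is the empirical measure
\[
  \mu_t=\frac1N\sum_{j=1}^N\delta_{(x_j(t),v_j(t))}
\]
on $[0,1]\times\R$. Write $\mathcal M_\theta(v)=(2\pi\theta)^{-1/2}e^{-v^2/2\theta}$, and let $\operatorname{dist}$ be the bounded Lipschitz metric. Given $\Theta>1$, define
\[
  \Delta(t)=\Bigl|Q(t)-\frac{n_1}N\Bigr|
  +\inf_{1/\Theta\le\theta\le\Theta}\operatorname{dist}\bigl(\mu_t,\ \mathcal M_\theta(v)\,dx\,dv\bigr).
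\]
Thus $\Delta(t)$ is small when both gases are nearly uniform and Maxwellian, with the same density and the same temperature.

\begin{thm}\label{thm:main}
For each $K\ge2$ there is $b_0>0$ with the following property. Fix a shape that satisfies the Main Assumption and has $b\le b_0$. Then there is $\Theta$ such that, for each $\delta>0$ and each mass $M\ge M_0(\delta)$, there are $T$, $L_0$ and $N_0$ for which
\[
  P\Bigl(\operatorname{Leb}\{t\in[t_0,t_0+T]:\Delta(t)>\delta\}>\delta T\Bigr)\le e^{-N}
\]
whenever $L\ge L_0$, $N\ge N_0$, $t_0\ge0$, and $P$ is $K$-admissible.
\end{thm}

\begin{rem}
No relation between $N$ and $L$ is required. The theorem covers the thermodynamic limit $L\to\infty$ at fixed density, where it gives equilibrium on the time scale $L$ in the original units. It also covers the limit $N\to\infty$ in one fixed, sufficiently long container. By a union bound, with probability at least $1-e^{-N/2}$ the system is near equilibrium during most of each of the first $e^{N/2}$ time intervals of length $T$.
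\end{rem}

\begin{rem}
The condition $b\le b_0$ serves only to keep the piston away from the baffles. The area fraction $q$ may be arbitrarily small. Our proof does need $q>0$, and it says nothing about the plain cylinder.
\end{rem}

\begin{rem}
The theorem has three further limitations. The accuracy $\delta$ requires a heavy piston, although we expect exact convergence for every $M$. The proof gives no bound on $T$, which should be of order $M$. Finally, we do not identify the common temperature $\theta$ with twice the axial energy per particle, because we have not excluded that a vanishing fraction of the particles carries part of the energy. The final position $n_1/N$ of the piston does not depend on this last point.
\end{rem}

\section{Preparatory material}\label{sct:prep}

Set $\kappa=\log K+3$ and $E=4\kappa+4$, and define $b_0$ by $3(7b_0)^{1/K}=e^{-\kappa-1}$. We always assume that $b\le b_0$ and $n_1,n_2\ge N/K$. We also write
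\[
  \alpha=2(b-b'),\qquad\beta=2b,
\]
so that $\alpha/\beta$ is irrational. A time $t$ is \emph{bad} if $\Delta(t)>\delta$. Let $B_T$ be the event that the bad times in $[0,T]$ have measure greater than $\delta T$. Let $G_T$ be the event that
\begin{equation}\label{eq:apriori}
  MV^2+\sum_jv_j^2\le EN\qquad\text{and}\qquad 6b\le Q\le1-6b
\end{equation}
throughout $[0,T]$. The first of these quantities is conserved.

\subsection{Reduction to random baffles}

Consider the following process for the axial variables $z=(Q,V,x_j,v_j)$. The motion is as before, except that a particle reaching the plane of a baffle is reflected with probability $q$ and transmitted otherwise, independently of the past. This is a Markov process. The rule is symmetric and preserves speeds, so the axial Gibbs measure is invariant. We denote the stationary process, with time in $\R$, by $\PP$. It is unchanged when time and all velocities are reversed.

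\begin{prop}\label{prop:random}
There is $\Theta$ such that, for each $\delta>0$ and each sufficiently large $M$, there are $T$ and $N_0$ with
$\PP(G_T\cap B_T)\le e^{-\kappa N}$ for all $N\ge N_0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prop:random}]
Since $\mathbf P$ is invariant, it suffices to show that $\mathbf P(B_T)\le K^{-N}e^{-N}$.

\paragraph*{Step 1: The \emph{a priori} bounds.}
By Chebyshev's Inequality, the first bound in~\eqref{eq:apriori} fails with probability at most $2^{(N+1)/2}e^{-EN/4}$. The density of $Q$ is proportional to $Q^{n_1}(1-Q)^{n_2}$, so $\mathbf P(Q\le7b)\le3^{N+1}(7b)^{N/K}$. If the piston is left of $6b$ at some time in $[0,T]$, then either $Q(0)\le7b$ or $\int_0^T|V|1_{\{Q\le7b\}}dt\ge b$. Because $V$ is independent of $Q$, this has probability at most $(1+T/b)\mathbf P(Q\le7b)$. The right end is handled in the same way. Hence $\mathbf P(G_T^c)\le e^{-\kappa N}$ for large $N$.

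\paragraph*{Step 2: Comparison of the two processes.}
Condition on $z(0)$ and on the transverse speeds $p_j$. A list of the outcomes of all encounters with the baffle planes determines the axial orbit on $[0,T]$. In particular, it determines the times $t_{j,1}<t_{j,2}<\cdots$ of the encounters of particle $j$. Under $\mathbf P$ the transverse motions are independent. So the probability of the list under $\mathbf P$, divided by its probability under $\PP$, is $\prod_j\Lambda_j$, where
\[
  \Lambda_j=\frac{\mathrm m\bigl(\bigcap_k\varphi_{-Lp_jt_{j,k}}A_{j,k}\bigr)}{\prod_k\mathrm m(A_{j,k})}
\]
and each $A_{j,k}$ is the set of states over $\mathcal B$ or its complement.

Let $e_j=\int_0^Tv_j^2\,dt$. On $G_T$ we have $\sum e_j\le ETN$, and a particle travels at least the distance $\ell_0=\min(2b',b-b')$ between encounters. By the Cauchy--Schwarz Inequality, particle $j$ has at most $1+(Te_j)^{1/2}/\ell_0$ encounters, and they are at least $\ell_0^2/e_j$ apart in time.

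Call particle $j$ exceptional if $e_j>R$ or $p_j<p_0$. Given $R$, choose $p_0>0$ so small that, outside an event of probability $e^{-\kappa N}$, at most $N/R$ particles have $p_j<p_0$. There are then at most $\zeta N$ exceptional particles, where $\zeta=(ET+1)/R$. Together they have at most $(\zeta+T(E\zeta)^{1/2}/\ell_0)N$ encounters, and each encounter contributes at most a factor $1/\min(q,1-q)$. For large $R$, the product of their $\Lambda_j$ is therefore at most $2^N$. By the Main Assumption there is $L_0$ such that $\Lambda_j\le2$ for every other particle when $L\ge L_0$. Thus
\[
  \mathbf P(B_T)\le2e^{-\kappa N}+4^N\PP(G_T\cap B_T)\le(2+4^N)e^{-\kappa N}\le K^{-N}e^{-N}.\qedhere
\]
\end{proof}

The rest of the paper proves Proposition~\ref{prop:random}. The mass $M$ is fixed until Section~\ref{sct:heavy}. We give definitions and proofs for the left gas; the right gas is its mirror image.

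\subsection{Time intervals with little entropy production}

Let $\QQ$ be a probability measure on paths with $\QQ\le e^{\kappa N}\PP$. For a $\sigma$-algebra or a random variable $\mathcal A$, let $H(\mathcal A)\le\kappa N$ be the relative entropy of $\QQ$ with respect to $\PP$ on $\mathcal A$. Put $H(\mathcal A\mid\mathcal C)=H(\mathcal A,\mathcal C)-H(\mathcal C)$. We use two standard facts.
\begin{itemize}
\item[(E1)] If $\mathcal A$ and $\mathcal C'$ are conditionally independent given $\mathcal C$ under $\PP$, then by convexity $H(\mathcal A\mid\mathcal C)\le H(\mathcal A\mid\mathcal C,\mathcal C')$.
\item[(E2)] If $A\in\mathcal A\vee\mathcal C$ and $\PP(A\mid\mathcal C)\le p<1$ holds $\QQ$-almost surely, then $\QQ(A)\le(H(\mathcal A\mid\mathcal C)+\log2)/\log(1/p)$.
\end{itemize}
Write $z[t,t']$ for the path on $[t,t']$, and define
\[
  H^+[t,t']=H\bigl(z[t,t']\mid z(t)\bigr),\qquad H^-[t,t']=H\bigl(z[t,t']\mid z(t')\bigr).
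\]
These measure how far the outcomes at the baffles are from being independent trials, forward and backward in time. By the Markov property and (E1), both are superadditive over adjacent intervals. In particular, both increase with the interval.

\begin{defn}
A sequence of measures $\QQ\le e^{\kappa N}\PP$, with $N\to\infty$, is \emph{quiet} if the following holds on every bounded time interval: $H^\pm=o(N)$, and~\eqref{eq:apriori} holds $\QQ$-almost surely for all large $N$.
\end{defn}

\begin{lem}\label{lem:quiet}
Suppose that the conclusion of Proposition~\ref{prop:random} fails for the mass $M$. Then for each $S>0$ there is a quiet sequence under which, with probability at least $\delta/4$, the bad times in $[0,S]$ have measure at least $\delta S/4$.
\end{lem}

\begin{proof}
There is a sequence with $T,N\to\infty$ along which $\QQ=\PP(\,\cdot\mid G_T\cap B_T)\le e^{\kappa N}\PP$. By superadditivity,
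\[
  \int_\R H^\pm[t-\sqrt T,t+\sqrt T]\,dt\le2\sqrt T\kappa N .
\]
So both integrands are at most $T^{-1/4}N$ outside a set of measure $4\kappa T^{3/4}$. The expected fraction of bad times in $[t,t+S]$ is at least $\delta/2$ for a set of $t\in[0,T]$ of measure at least $\delta T/2-S$. For large $T$, some $t\in[\sqrt T,T-\sqrt T]$ has both properties. Move the origin of time to this $t$.
\end{proof}

From here to the end of Section~\ref{sct:chaos} we fix a quiet sequence. Limits of random quantities are in $\QQ$-probability.

For $0<\eta<b$, put $\omega(\eta)=(\kappa+1)/\log(b/\eta)$. Call a state \emph{$\eta$-spread} if no interval of length $\eta$ contains more than $\omega(\eta)N$ of the positions $x_j$, or more than $\omega(\eta)N$ of the velocities $v_j$.

\begin{lem}\label{lem:spread}
For fixed $t$ and $\eta$, the state $z(t)$ is $\eta$-spread with probability tending to $1$.
\end{lem}

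\begin{proof}
It suffices to consider the intervals $[m\eta,(m+2)\eta]$, $m\in\mathbb Z$. Under $\PP$, given $Q\in[6b,1-6b]$, the particles are independent, and each has its position (or its velocity) in a given interval with probability at most $\eta/b$. Summing over the intervals and over the sets of particles, we find that the $\PP$-probability of failure is at most $C_\eta2^N(\eta/b)^{\omega(\eta)N}=C_\eta(2/e)^Ne^{-\kappa N}$.
\end{proof}

\subsection{The streams are steady}

The \emph{gate} is the set of one-particle states with $b\le x<b+\beta$ and $v>0$. On it we use the coordinates $y=x-b$ and $s=v$. Define a measure on speeds by
\[
  g_t^N=\frac1{N\beta}\sum_{j\text{ in the gate at time }t}\delta_{s_j},\qquad g^N=g_0^N .
\]
We also define a measure $\tilde\mu_t$ on $[0,1]\times\R$, which describes the left gas as seen from the plane $x=b$. On $\{x<b\}$ it equals $\mu_t$. On $\{x\ge b\}$ we take each path that leaves this plane to the right before time $t$, and each path that arrives at it from the right after time $t$. We extend these paths as straight lines, ignoring the piston, and give mass $1/N$ to the state of each line at time $t$.

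\begin{lem}\label{lem:steady}
For each $t$ we have $g_t^N-g^N\to0$ vaguely on $(0,\infty)$. For each continuous function $f$ with compact support in $[0,1]\times(\R\setminus\{0\})$,
\[
  \int f\,d\tilde\mu_t-\iint\bigl(f(x,s)+f(x,-s)\bigr)\,dx\,g^N(ds)\to0 .
\]
\end{lem}

\begin{proof}
Fix one of the planes $x=b'$, $x=b$. Give mass $1/N$ to the pair (time, speed) of each encounter with it. Let $\mathrm{In}^\pm$ be the part of this measure where the velocity before the encounter has sign $\pm$, and let $\mathrm{Out}^\pm$ be the part where the velocity afterward has sign $\pm$. While~\eqref{eq:apriori} holds, each particle contributes a bounded number of atoms to a given compact subset of $\R\times(0,\infty)$. So we may pass to a subsequence along which all of these measures converge jointly in law, in the vague topology.

Under $\PP$, the integral of a test function against $\mathrm{Out}^\pm-(1-q)\mathrm{In}^\pm-q\,\mathrm{In}^\mp$ is a sum of martingale differences of size $\mathcal O(1/N)$. If we stop when~\eqref{eq:apriori} fails, there are $\mathcal O(N)$ of them. Azuma's Inequality, (E2) and $H^+=o(N)$ give the first of the following identities for the limit. Time reversal and $H^-=o(N)$ give the second:
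\[
  \mathrm{Out}^\pm=(1-q)\mathrm{In}^\pm+q\,\mathrm{In}^\mp,\qquad
  \mathrm{In}^\pm=(1-q)\mathrm{Out}^\pm+q\,\mathrm{Out}^\mp .
\]
Hence $\mathrm{In}^+-\mathrm{In}^-=(1-2q)^2(\mathrm{In}^+-\mathrm{In}^-)$, and all four measures coincide.

A free flight of length $h$ acts by $(t,s)\mapsto(t+h/s,s)$. Following the particles from $b'$ to the wall and back, and from $b'$ to $b$ and back, we see that the common measure at $b'$ is invariant for $h=2b'$ and for $h=\alpha$. These numbers generate a dense subgroup of $\R$, so it is invariant for every $h$. It therefore has the form $s\,dt\,g(ds)$ with a random measure $g$, and the measure at $b$ is the same. The measures $g_t^N$ and $\tilde\mu_t$ are obtained from these fluxes by free flight. Thus they converge, jointly in law, to $g$ and to the product of $dx$ with the even extension of $g$. The lemma follows.
\end{proof}

\section{Molecular chaos at the piston}\label{sct:chaos}

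A \emph{trip} of a left particle is a maximal time interval that it spends in $\{x>b\}$. Each trip has a \emph{first collision} with the piston. Any later collisions on the same trip are \emph{recollisions}. Define
\[
  w(t)=\sup_{t'<t}\frac{Q(t)-Q(t')}{t-t'},\qquad D(t,s)=(s-V(t))\,1_{\{s>w(t)\}} .
\]
The line of slope $s>0$ through $(t,Q(t))$ has not met the piston before time $t$ exactly when $s>w(t)$. So $D(t,s)$ is the rate at which the piston meets new lines of that slope. The next proposition says that first collisions occur as if the incoming particles were placed on these lines independently of the piston.

\begin{prop}\label{prop:chaos}
Let $S>0$ and $\Phi\in\mathcal C_c^1((0,\infty)\times\R)$. Along a quiet sequence,
\[
  \frac1N\sum_{\substack{\text{first collisions}\\ \text{in }[0,S]}}\Phi(s,V)
  -\int_0^S\!\!\int\Phi(s,V(t))\,D(t,s)\,g^N(ds)\,dt\to0 .
\]
In the sum, $s$ and $V$ are the velocities of the particle and the piston just before the collision.
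\end{prop}

\begin{proof}
We may assume that $\Phi\ge0$. In this proof, $C$ depends only on $\Phi$, $S$ and the shape.

\paragraph*{Step 1: A splitting according to speeds and times.}
Fix $\eta\in(0,1/10)$. Partition a compact interval of positive speeds, containing all those in the support of $\Phi$, into intervals $I=[s_0,s_1)$ with $s_1\le(1+\eta\beta)s_0$. Fix one such $I$ and a time $\tau$. The \emph{gate particles} are those in the gate at time $\tau$ with speed in $I$. Let $n$ be their number and $(y_j,s_j)$ their states. We call
\[
  F=[(1-\eta)\beta,\beta)\qquad\text{and}\qquad[0,(1-2\eta)\beta)
\]
the \emph{front} and the \emph{rear} of the gate.

For $(y,s)\in[0,\beta)\times I$, let $t$ be the first time after $\tau$ at which the line $b+y+s(t-\tau)$ meets the path of the piston. Then $t\le\tau+1/s_0$. Put
\begin{equation}\label{eq:u}
  u(y,s)=1_F(y)\,1_{[0,S]}(t)\,s\,\Phi(s,V(t-)),\qquad
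  \bar u(s)=\frac1\beta\int_0^\beta u(y,s)\,dy .
\end{equation}
Note that $0\le u\le C$ and $\bar u\le C\eta$. In Steps 2 through 4 we show that
\begin{equation}\label{eq:claim}
  \Bigl|\sum_{\text{gate}}u(y_j,s_j)-\sum_{\text{gate}}\bar u(s_j)\Bigr|\le C\eta^2n+o(N).
\end{equation}

\paragraph*{Step 2: The positions in the gate are random.}
Let $\mathcal Ry=y+\alpha\bmod\beta$, an irrational rotation of $[0,\beta)$. Choose $k$ so large that every orbit segment of length $k$ has at most $3\eta k$ points outside the rear. Under both $\PP$ and $\QQ$, attach to the particles variables $\xi_j$ that are uniform on $\{1,\dots,k\}$ and independent of each other and of the path. For a gate particle, put $\lambda_j=\mathcal R^{-\xi_j}y_j$.

Let $\tau'=\tau-2\beta/s_0$, and let $X_j$ be the state of a gate particle at time $\tau'$. Write $X$ and $\xi$ for the lists $(X_j)$ and $(\xi_j)$ over the gate particles. Let $\mathcal G$ be generated by the set of gate particles, their values $(\lambda_j,s_j)$, and the paths on $[\tau',\tau]$ of the piston and all other particles.

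During $[\tau',\tau]$ a gate particle travels a distance between $2\beta$ and $2.2\beta$, and it visits $x=b$. So it stays in $\{x<6b\}$. Consider $\PP$ conditioned on $\mathcal G$, on the event that $Q\ge6b$ during $[\tau',\tau]$. Running the process backward from the Gibbs state at time $\tau$, we see that the gate particles do not influence the rest of the system. The pairs $(X_j,\xi_j)$ are therefore independent, and each $\xi_j$ is uniform. A gate particle has a bounded number of encounters with the baffles, so the nonzero probabilities in the law of $(X_j,\xi_j)$ are bounded below by a constant depending on $k$ and the shape.

We claim that the support of this law, regarded as a bipartite graph, is connected. A particle that reaches $x=b$ from the right can leave it to the right after an excursion of length $0$, $\alpha$ or $\beta$, by being reflected at $b$, at $b'$, or at the wall. Consecutive values of $\xi_j$ correspond to positions $y$ and $\mathcal Ry$, where $y+\alpha=\mathcal Ry+h$ with $h\in\{0,\beta\}$. Consider the state moving left at $x=b+s_j(\tau-\tau')-y-\alpha>b$. It leads to $y$ by an excursion of length $\alpha$, and to $\mathcal Ry$ by one of length $h$. This proves the claim, and so the following lemma applies. Its proof is in Section~\ref{sct:appendix}.

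\begin{lem}\label{lem:twosided}
Suppose that under a reference law the pairs $(X_j,\xi_j)$, $1\le j\le n$, are independent. Suppose that each has a finite, connected support on which all probabilities are at least $c$. For each $\zeta>0$ there is $C(\zeta,c)$ such that the relative entropies of any absolutely continuous law satisfy
\[
  H(\xi)\le\zeta n+C(\zeta,c)\bigl(H(\xi\mid X)+H(X\mid\xi)\bigr).
\]
\end{lem}

Now $(X,\mathcal G)$ determines $z(\tau')$, and $(\xi,\mathcal G)$ determines $z(\tau)$. Also $H(X,\xi,\mathcal G)\le H(z[\tau',\tau])$, because the auxiliary variables add no relative entropy. Hence
\[
  H(\xi\mid X,\mathcal G)\le H^+[\tau',\tau],\qquad H(X\mid\xi,\mathcal G)\le H^-[\tau',\tau].
\]
Lemma~\ref{lem:twosided}, applied conditionally on $\mathcal G$, gives $H(\xi\mid\mathcal G)=o(N)$. By (E1), the entropy of $z[\tau,\tau+1/s_0]$ given $(\xi,\mathcal G)$ is at most $H^+[\tau',\tau+1/s_0]$. Therefore
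\begin{equation}\label{eq:fresh}
  H\bigl(\xi,\,z[\tau,\tau+1/s_0]\bigm|\mathcal G\bigr)=o(N).
\end{equation}

\paragraph*{Step 3: A martingale along the path of the piston.}
We work under $\PP$, conditioned on $\mathcal G$. We also fix in advance, for each particle, the sequence of its future outcomes at the baffles. Gate particle $j$ occupies one of $k$ parallel \emph{candidate} lines, those through $(\mathcal R^l\lambda_j,s_j)$ for $1\le l\le k$. Reveal whether each candidate is occupied, in the order in which the piston meets them.

The information revealed so far determines the next candidate and the path of the piston up to the meeting. In particular, it determines the value of $u$ on that candidate. If the candidate belongs to $j$, the conditional probability that it is occupied is $0$ when $j$ has already been found. Otherwise it is $1/(k-m)$, where $m$ is the number of earlier candidates of $j$. Subtracting these conditional means from $\sum u(y_j,s_j)$ leaves a martingale with at most $kN$ bounded increments.

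Define
\[
  u_k(y,s)=\frac1k\sum_{l=1}^ku(\mathcal R^ly,s).
\]
Only candidates in the front contribute, and for these $m\le3\eta k$. So each particle contributes at most $C\eta$ to the sum of the conditional means. A particle in the rear is found after all of its front candidates have been met, and so it contributes $u_k(\lambda_j,s_j)$, up to an error of at most $C\eta^2$. The particles lie outside the rear independently, each with probability at most $3\eta$. We apply Azuma's Inequality to the martingale and to the number of such particles. By (E2) and~\eqref{eq:fresh}, we conclude that under $\QQ$,
\begin{equation}\label{eq:martingale}
  \Bigl|\sum_{\text{gate}}u(y_j,s_j)-\sum_{\text{rear}}u_k(\lambda_j,s_j)\Bigr|
  +\sum_{\text{gate, not rear}}\bar u(s_j)\le C\eta^2n+o(N).
\end{equation}

\paragraph*{Step 4: Use of the rear particles as probes.}
The function $u$ may oscillate on the scale $1/N$. Nevertheless, its averages converge uniformly. The following lemma is also proved in Section~\ref{sct:appendix}.

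\begin{lem}\label{lem:averaging}
There are numbers $\zeta_k\to0$ such that $\|u_k-\bar u\|_{L^2([0,\beta)\times I)}\le\zeta_k$ for every continuous, piecewise linear path $Q$ in $[0,1]$ with $Q(\tau)\ge6b$.
\end{lem}

During the time $1/s_0$, a rear particle gains less than $\eta\beta$ on any line that starts in $F\times I$. Hence the piston meets all of these lines before it meets a rear particle. It follows that $u$ does not change if the rear particles are deleted at time $\tau$.

Now condition $\PP$ on the set of rear particles, on the state at time $\tau$ of everything else, and on the future outcomes of the other particles at the baffles. Assume that $Q(\tau)\ge6b$. Then $u$ is a fixed function, while the pairs $(\lambda_j,s_j)$ of the rear particles are independent, with densities bounded independently of $k$. For each $A>0$, Lemma~\ref{lem:averaging} shows that the conditional expectation of
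\[
  \exp\Bigl(A\sum_{\text{rear}}|u_k(\lambda_j,s_j)-\bar u(s_j)|\Bigr)
\]
is at most $(1+C_{A,I}\zeta_k)^N$. This is at most $e^N$ if $k$ is large. Since $\QQ\le e^{\kappa N}\PP$, the sum in the exponent is at most $(\kappa+2)N/A$ with $\QQ$-probability tending to $1$. Combine this with~\eqref{eq:martingale}. The left side of~\eqref{eq:claim} depends on neither $k$ nor $A$, so~\eqref{eq:claim} follows.

\paragraph*{Step 5: Integration over $\tau$.}
A particle with speed $s$ spends the time $\eta\beta/s$ in the front. So the integral over $\tau\in[-1/s_0,S]$ of the first sum in~\eqref{eq:claim} equals $\eta\beta\sum\Phi(s,V)$, where the sum is over the first collisions in $[0,S]$ with $s\in I$.

The second sum is $N\beta\int_I\bar u\,dg_\tau^N$. Changing variables from $y$ to the meeting time gives
\[
  \beta\bar u(s)=\int_0^Ss\,\Phi(s,V(t))\,D(t,s)\,1_F\bigl(Q(t)-b-s(t-\tau)\bigr)\,dt .
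\]
For each $t$, the integrand is a uniformly Lipschitz function of $s$ times the indicator of an interval. Thus $\bar u$ has bounded variation, uniformly in the path. By Lemmas~\ref{lem:spread} and~\ref{lem:steady}, $g_\tau^N-g^N$ tends to zero uniformly over the subintervals of $I$. We may therefore replace $g_\tau^N$ by $g^N$, with an error $o(N)$. After this replacement, the integral over $\tau$ of the second sum is
\[
  N\eta\beta\int_0^S\!\!\int_I\Phi\,D\,g^N(ds)\,dt .
\]
All errors are bounded by $CN$, so the terms $o(N)$ may be integrated. Divide by $N\eta\beta$ and sum over $I$. Because the numbers $n$ add up to at most $N$, the expression in the proposition is at most $C\eta+o(1)$ in absolute value. Finally, $\eta$ was arbitrary.
\end{proof}

\section{Proof of the main result}\label{sct:proof}

Suppose that, for some $\delta$, the conclusion of Proposition~\ref{prop:random} fails for a sequence of masses $M\to\infty$. We will reach a contradiction. In this section, constants $C$ do not depend on $M$, $\delta$ or $\Theta$. The value of $\Theta$ is chosen in Proposition~\ref{prop:maxwell}.

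We now treat the two gases together, with an index $i=1,2$ and signs $\sigma_1=1$, $\sigma_2=-1$. Thus
\[
  w_i(t)=\sup_{t'<t}\sigma_i\frac{Q(t)-Q(t')}{t-t'},\qquad
  D_i(s)=(s-\sigma_iV)\,1_{\{s>w_i\}} .
\]

\subsection{The steady state for a fixed mass}\label{sct:steady}

Fix one of the masses. For each integer $S$, take the quiet sequence of Lemma~\ref{lem:quiet}. By Lemmas~\ref{lem:spread} and~\ref{lem:steady} and Proposition~\ref{prop:chaos}, we can pick one $N\ge S$ and one orbit, satisfying~\eqref{eq:apriori} on $[-S,2S]$, with the following properties for both gases.
\begin{itemize}
\item The bad times in $[0,S]$ have measure at least $\delta S/4$.
\item The state is $(1/m)$-spread for all integers $1/b<m\le S$, at time $0$ and at all times in $[0,S]$ outside a set of measure $1$.
\item For the first $S$ members of fixed countable dense families of test functions, the error in Proposition~\ref{prop:chaos} is at most $1/S$. So are the averages over $t\in[0,S]$ of the absolute errors in Lemma~\ref{lem:steady}.
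\end{itemize}
No probability remains in the argument from this point on.

Consider a trip of a particle of gas $i$. Let $s$ and $s'$ be its initial and final speeds, and let $V$ be the velocity of the piston just before the first collision. Every collision decreases $\sigma_iv$. Hence~\eqref{eq:collision} gives
\begin{equation}\label{eq:trip}
  s'=s-\eps s-M\eps\,\sigma_iV+r,
\end{equation}
where $r\ge0$ is the total momentum exchanged in the recollisions. Give mass $1/(NS)$ to the triple $(s,V,r)$ of each trip contained in $[0,S]$.

These measures are bounded and tight. Indeed, a trip crosses an interval of length $5b$ in each direction, so the integral of $v^2$ over it is at least $5b(s+s')$. By~\eqref{eq:apriori}, the integral of $s+s'$ is at most $E/5b$. A trip lasts at least $5b/s$, so the set $\{s\le\eta\}$ has mass at most $\eta/5b$. Finally, $|V|\le s+s'$ and $r\le s+s'$.

Let $S\to\infty$ along a subsequence so that the following weak limits exist:
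\begin{itemize}
\item the limit $\nu_i$ of the measures just defined;
\item the limit $g_i$ of the measures $g^N$ for gas $i$;
\item the limit $\pi$ of the distribution of $(V,w_1,w_2)\in[-\infty,\infty]^3$ at a uniformly chosen time in $[0,S]$.
\end{itemize}
We write $\avg\cdot$ for the mean with respect to $\pi$. Let $\mathcal O_i(s)$ be the event $\{w_i<s,\ |V|<\infty\}$, and set $D_i(s)=0$ off this event. Since $w_i\ge\sigma_iV$, we have $D_i\ge0$.

\begin{lem}\label{lem:limit}
The limits have the following properties.
\begin{itemize}
\item[\emph{(a)}] $\int(1+s^2)\,dg_i\le C$ and $\int s\,dg_i\ge1/C$. An open interval of length $1/m$ has $g_i$-measure at most $C\omega(1/m)$.
\item[\emph{(b)}] Under $\nu_i$, both $s$ and $s'$ have the distribution $s\,g_i(ds)$. For every $\nu_i$-integrable $\Phi$,
\[
  \int\Phi(s,V)\,d\nu_i=\int\avg{\Phi(s,V)D_i(s)}g_i(ds).
\]
\item[\emph{(c)}] For every Lipschitz function $\chi$,
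\[
  \Bigl|\sum_i\int\avg{D_i\,[\chi(V+\sigma_i\eps D_i)-\chi(V)]}dg_i\Bigr|
  \le\frac{\Lip\chi}M\sum_i\int r\,d\nu_i .
\]
\end{itemize}
\end{lem}

\begin{proof}
The upper bounds in (a) follow from~\eqref{eq:apriori} and from the state at time $0$ being spread. In particular, $g_i$ has no atoms. So $\{s=w_i\}$ is a null set for $g_i\otimes\pi$, and the formula in (b) is the limit of Proposition~\ref{prop:chaos}, divided by $S$.

A trip begins with the time $\beta/s$ in the gate, and at most $2N$ trips are cut by the ends of $[0,S]$. Averaging Lemma~\ref{lem:steady} over time, we find that $s$ has the distribution $s\,g_i(ds)$. The baffles preserve speeds, so the final speed of a trip is the initial speed of the same particle's next trip. Hence $s'$ has the same distribution as $s$. This proves (b).

For the lower bound in (a), we count the distance traveled by gas $i$ during $[0,S]$. The states are spread and $n_i\ge N/K$, so this distance is at least $NS/C$. A trip has length at most $2$, because the velocity is monotone along it. By Lemma~\ref{lem:steady} and the energy bound, the distance traveled between trips is $NS(2b\int s\,dg_i+o(1))$. The total mass of $\nu_i$ is $\int s\,dg_i$, and so $(2+2b)\int s\,dg_i\ge1/C$.

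For (c), suppose first that $\chi$ has finite total variation $\operatorname{Var}\chi$. The sum of $\chi(V^+)-\chi(V)$ over all collisions in $[0,S]$ telescopes, and so it is bounded. At a collision on the left, \eqref{eq:collision} and $M\ge1$ give
\[
  [V,V^+]\subset[v^+,v],\qquad V^+-V=(v-v^+)/M .
\]
The intervals $[V,V^+]$ that belong to a single trip therefore do not overlap. The same holds on the right. So a trip contributes at most $\operatorname{Var}\chi$ to the sum, and its recollisions contribute at most $\min(\operatorname{Var}\chi,\ r\Lip\chi/M)$. Divide by $NS$ and let $S\to\infty$. The trips cut by the ends of $[0,S]$ disappear, the remaining functions are bounded and continuous, and (c) follows from (b). For a general Lipschitz $\chi$, truncate its argument and use dominated convergence.
\end{proof}

\subsection{The steady states of a heavy piston}\label{sct:heavy}

We now let $M\to\infty$. By Lemma~\ref{lem:limit}(a), we may assume that $g_i$ converges weakly to a measure $g_i^\infty$ with no atoms, and that the first moments converge.

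\begin{prop}\label{prop:maxwell}
There are $\rho>0$ and $\theta\in[1/\Theta,\Theta]$, where $\Theta$ depends only on $K$ and the shape, such that $g_1^\infty=g_2^\infty=\rho\mathcal M_\theta(s)\,ds$. Furthermore, $\pi(w_i\ge\eta)\to0$ for each $\eta>0$.
\end{prop}

\begin{proof}
Put $W=M^{1/2}V$. For a convex $\mathcal C^2$ function $\chi$, write
\[
  R_\chi(W,h)=\chi(W+h)-\chi(W)-\chi'(W)h\ge0 .
\]

\paragraph*{Step 1: The balance of speed.}
By Lemma~\ref{lem:limit}(b), $\avg{D_i(s)}=s$ for $g_i$-almost every $s$. Since $-\sigma_iV=D_i-s$ wherever $D_i\neq0$,
\begin{equation}\label{eq:variance}
  \avg{-\sigma_iVD_i}=\avg{D_i^2}-s^2=\avg{(D_i-s)^2}.
\end{equation}
Integrate~\eqref{eq:trip} with respect to $\nu_i$. As $s$ and $s'$ have the same distribution, we obtain
\begin{equation}\label{eq:speed}
  \int r\,d\nu_i+M\eps\int\avg{(D_i-s)^2}dg_i=\eps\int s^2\,dg_i .
\end{equation}
Both terms on the left are nonnegative, and the right side is at most $C/M$. Now $(D_i-s)^2$ equals $V^2$ on $\mathcal O_i(s)$ and $s^2$ elsewhere. Hence
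\begin{equation}\label{eq:bounds}
  \int r\,d\nu_i\le\frac CM,\qquad
  \int\avg{W^21_{\mathcal O_i(s)}}dg_i\le C,\qquad
  \int s^2\,\pi\bigl(\mathcal O_i(s)^c\bigr)\,dg_i\le\frac CM .
\end{equation}

By Lemma~\ref{lem:limit}(a), there is $s_*>1$, independent of $M$, with $g_i([1/s_*,s_*])\ge1/C$. The events $\mathcal O_i(s)$ increase with $s$. So~\eqref{eq:bounds} gives $\pi(\mathcal O_i(s_*))\to1$ and $\avg{\min(W^2,M)}\le C$. Along a subsequence, $W$ converges in distribution to a real random variable $W_\infty$, and
\[
  \theta:=\avg{W_\infty^2}<\infty .
\]

\paragraph*{Step 2: The balance for the piston.}
Let $h_i=\sigma_i\eps M^{1/2}D_i$ be the jump of $W$ at a first collision. By Lemma~\ref{lem:limit}(c) and~\eqref{eq:bounds}, for each fixed Lipschitz function $\chi$,
\begin{equation}\label{eq:piston}
  \sum_i\int\avg{D_i\,[\chi(W+h_i)-\chi(W)]}dg_i=\mathcal O(M^{-3/2}).
\end{equation}
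Take $\chi(W)=W$, and use~\eqref{eq:variance} and~\eqref{eq:speed}. We find that the pressures nearly balance:
\begin{equation}\label{eq:pressure}
  \int s^2\,dg_1-\int s^2\,dg_2=\mathcal O(1/M).
\end{equation}

Now let $\chi$ be convex, Lipschitz and $\mathcal C^2$. The part of~\eqref{eq:piston} that is linear in $h_i$ equals $\eps M^{1/2}\sum_i\sigma_i\int\avg{\chi'(W)D_i^2}dg_i$. Here we may set $\chi'(\pm\infty)=0$. We have
\[
  \bigl|D_i^2-s^2+2\sigma_isV1_{\mathcal O_i(s)}\bigr|=(D_i-s)^2 .
\]
Substitute this, use~\eqref{eq:speed} and~\eqref{eq:pressure}, and divide by $\eps$. The result is
\begin{equation}\label{eq:fd}
  \frac1\eps\sum_i\int\avg{D_iR_\chi(W,h_i)}dg_i
  =2\sum_i\int s\avg{W\chi'(W)1_{\mathcal O_i(s)}}dg_i+\mathcal O(M^{-1/2}).
\end{equation}
By the Cauchy--Schwarz Inequality and~\eqref{eq:bounds}, the right side is bounded. For the same reason, the event $\{|W|>A\}$ contributes at most $C\Lip\chi\cdot\pi(|W|>A)^{1/2}$ to it.

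We use~\eqref{eq:fd} twice. First take $\chi=(1+W^2)^{1/2}$. Choose $A$ so that $\mathcal O_i(s_*)\cap\{|W|\le A\}$ has probability at least $1/2$ for large $M$. On this event $R_\chi(W,h)\ge\min(h^2,|h|)/C$, and $D_i\ge s/2$ for $s\ge s_*$. Therefore
\[
  \int_{s\ge s_*}s^2\min(s,M^{1/2})\,dg_i\le C .
\]
Thus $s^2$ is uniformly integrable, and by~\eqref{eq:pressure},
\begin{equation}\label{eq:pressure2}
  \int s^2\,dg_1^\infty=\int s^2\,dg_2^\infty .
\end{equation}

Next let $\chi'(0)=0$, and let $\chi''$ have compact support and values in $[0,1]$. Then $0\le W\chi'(W)\le W^2$, and so the upper limit of the right side of~\eqref{eq:fd} is at most $2\theta\sum_i\int s\,dg_i^\infty$. On $\mathcal O_i(s)$, the function $\eps^{-1}D_iR_\chi(W,h_i)$ converges to $s^3\chi''(W)$, uniformly for $(s,W)$ in compact subsets of $(0,\infty)\times\R$. On such sets the complement of $\mathcal O_i(s)$ is negligible, by~\eqref{eq:bounds}. The integrand is nonnegative, so the lower limit of the left side is at least $\avg{\chi''(W_\infty)}\sum_i\int s^3\,dg_i^\infty$. Letting $\chi''$ increase to $1$, we obtain half of~\eqref{eq:heur1}:
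\begin{equation}\label{eq:lower}
  \sum_i\int s^3\,dg_i^\infty\le2\theta\sum_i\int s\,dg_i^\infty .
\end{equation}
In particular, $\theta>0$ and the third moments are finite.

\paragraph*{Step 3: The balance for each gas.}
Let $\phi$ be nondecreasing, convex, Lipschitz and $\mathcal C^2$ on $\R$, and put $d=-\eps s-M\eps\sigma_iV$. Since $r\ge0$, we have $\phi(s')\ge\phi(s+d)$. Hence
\[
  0=\int[\phi(s')-\phi(s)]\,d\nu_i\ge\int\avg{D_i\,[\phi'(s)d+R_\phi(s,d)]}dg_i .
\]
By~\eqref{eq:variance}, this says that
\[
  \int\Bigl(\phi'(s)\,M\avg{(D_i-s)^2}+\frac1\eps\avg{D_iR_\phi(s,d)}\Bigr)dg_i\le\int s^2\phi'(s)\,dg_i .
\]
Both integrands on the left are nonnegative. On $\mathcal O_i(s)$ they converge, locally uniformly, to $\phi'(s)W^2$ and $s\phi''(s)W^2$. The right side converges by uniform integrability. Passing to the limit as in Step 2, we find that $\psi=\phi'$ satisfies
\begin{equation}\label{eq:upper}
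  \theta\int(s\psi)'\,dg_i^\infty\le\int s^2\psi\,dg_i^\infty .
\end{equation}

Let $f\in\mathcal C_c^\infty(0,\infty)$ with $|f'|\le1$. Apply~\eqref{eq:upper} to $\psi(s)=\int_0^s(1+f')\vartheta$, where the cutoff $\vartheta\in\mathcal C_c(0,\infty)$ is nonnegative and increases to $1$. By monotone convergence, \eqref{eq:upper} holds for $\psi=s+f$. For $f=0$ it reads $2\theta\int s\,dg_i^\infty\le\int s^3\,dg_i^\infty$. In view of~\eqref{eq:lower}, this is an equality for both $i=1$ and $i=2$. Subtracting this equality, and using both $f$ and $-f$, we get
\[
  \theta\int(sf)'\,dg_i^\infty=\int s\,(sf)\,dg_i^\infty .
\]
This is~\eqref{eq:heur2} in the sense of distributions. So $g_i^\infty=\rho_i\mathcal M_\theta(s)\,ds$, and $\rho_1=\rho_2=\rho$ by~\eqref{eq:pressure2}.

Lemma~\ref{lem:limit}(a) gives $\rho(1+\theta)\le C$ and $\rho\,\theta^{1/2}\ge1/C$. These bounds confine $\theta$ to an interval $[1/\Theta,\Theta]$, and this fixes $\Theta$. Finally, the last bound in~\eqref{eq:bounds} gives $\pi(w_i\ge\eta)\int_0^\eta s^2\,dg_i\le C/M$. The integral has a positive limit, so $\pi(w_i\ge\eta)\to0$.
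\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
Let $\ell\to\infty$ sufficiently slowly as $M\to\infty$. For each $M$, take one of the orbits of Section~\ref{sct:steady}, with $S$ sufficiently large. By Proposition~\ref{prop:maxwell} and the choice of these orbits, the following hold at all times $t\in[0,S]$ outside a fraction that tends to zero.
\begin{itemize}
\item For both gases, $\tilde\mu_t$ is within $o(1)$ of $\rho\mathcal M_\theta(v)\,dx\,dv$, in a metric for vague convergence on $\{v\ne0\}$.
\item The state is $(1/m)$-spread for all integers $1/b<m\le\ell$.
\item $w_1(t+\ell)<\ell^{-2}$ and $w_2(t+\ell)<\ell^{-2}$.
\end{itemize}
The bad times make up a fraction at least $\delta/4$ of $[0,S]$. So for each large $M$ we can choose a bad time $t$ with these three properties.

By the third property, $|Q(t')-Q(t)|\le4/\ell$ whenever $|t'-t|\le\ell$. Consider the left gas in the region $\{x<Q(t)-4/\ell,\ |v|>1/\ell\}$. A straight line from a point of this region with $x\ge b$ reaches the plane $x=b$ within time $\ell$, forward or backward, without meeting the piston. Hence $\mu_t=\tilde\mu_t$ on this region. The same holds on the corresponding region to the right of the piston. By the second property, the mass of $\mu_t$ outside the two regions tends to zero, and no mass accumulates at $v=0$. By~\eqref{eq:apriori}, no mass escapes to infinity. Therefore
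\[
  \mu_t\to\rho\mathcal M_\theta(v)\,dx\,dv\qquad\text{weakly on }[0,1]\times\R .
\]
Each $\mu_t$ is a probability measure, so $\rho=1$. Also $n_1/N=\mu_t\{x<Q(t)\}$, so $Q(t)-n_1/N\to0$. Thus $\Delta(t)\to0$, although every chosen time is bad. This contradiction proves Proposition~\ref{prop:random}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Appendix to Section~\ref{sct:chaos}}\label{sct:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:twosided}]
First let $n=1$. The support has at most $1/c$ points, so up to relabeling there are finitely many possible supports. For a given support, the pairs consisting of a reference law and a second law form a compact set, on which all of the entropies are continuous. If $H(\xi\mid X)=0$, the density of the second law is a function of $X$. If $H(X\mid\xi)=0$, it is a function of $\xi$. If both vanish, then the density is constant by connectedness, and $H(\xi)=0$. So $H(\xi\mid X)+H(X\mid\xi)$ has a positive lower bound on the set $\{H(\xi)\ge\zeta\}$. Since $H(\xi)\le\log(1/c)$, the case $n=1$ follows.

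In general, put $U_j=(\xi_{j+1},\dots,\xi_n)$. The chain rule and (E1) give
\[
\begin{split}
  H(\xi)&=\sum_jH(\xi_j\mid U_j),\\
  H(\xi\mid X)&=\sum_jH(\xi_j\mid X,U_j)\ge\sum_jH(\xi_j\mid X_j,U_j),\\
  H(X\mid\xi)&=\sum_jH(X_j\mid\xi,X_1,\dots,X_{j-1})\ge\sum_jH(X_j\mid\xi_j,U_j).
\end{split}
\]
Apply the case $n=1$ to the conditional law of $(X_j,\xi_j)$ given $U_j$, and sum over $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:averaging}]
All constants below are independent of the path. Put $y_s(t)=Q(t)-b-s(t-\tau)$ for $\tau\le t\le\tau+1/s_0$. A line of speed $s$ is first met at time $t$ when $y_s$ reaches a new minimum. For fixed $t$, the speeds for which this happens form an interval. Changing variables in~\eqref{eq:u}, we see that $u(y,s)\,dy$ is the image under $y_s$ of $m(t,s)\,dt$, where
\[
  m(t,s)=1_{[0,S]}(t)\,s\,\Phi(s,V(t))\,(s-V(t))\,1_{I(t)}(s)
\]
and $I(t)\subset I$ is an interval. We have $0\le m\le C$, because $\Phi$ has compact support.

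Replace $1_{I(t)}(s)$ by $\min(1,\gamma^{-1}\operatorname{dist}(s,I(t)^c))$. This decreases $u$ by $\mathcal O(\gamma)$ in $L^1$, and so by $\mathcal O(\gamma^{1/2})$ in $L^2$. It therefore suffices to prove the lemma when $m$ is uniformly Lipschitz in $s\in\R$. Extend $u$ by zero, and define
\[
  c(h)=\iint u(y,s)\,u(y+h,s)\,dy\,ds .
\]
These functions are uniformly bounded. We claim that they are equicontinuous on $\{|h|\ge h_0\}$ for each $h_0>0$.

Let $t$ and $t'$ be the meeting times of the lines $(y,s)$ and $(y+h,s)$. Fix $a>0$, and split the integral according to whether $|t-t'|\le a$. If $|t-t'|\le a$, the running minimum of $y_s$ drops by at least $h_0$ on $[t-a,t+a]$. Its total drop is bounded, so for each $s$ the set of such $t$ has measure at most $Ca/h_0$. This part of $c(h)$ is therefore at most $Ca/h_0$.

On the other part we change variables from $(y,s)$ to $(t,t')$. This map is injective, since
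\[
  s=s(t,t',h):=\frac{Q(t')-Q(t)-h}{t'-t},\qquad y=y_s(t).
\]
Moreover $dy\,ds=(s-V(t))(s-V(t'))\,|t-t'|^{-1}dt\,dt'$. So this part of $c(h)$ equals
\[
  \iint_{|t-t'|>a}m\bigl(t,s(t,t',h)\bigr)\,m\bigl(t',s(t,t',h)\bigr)\,\frac{dt\,dt'}{|t-t'|},
\]
which is Lipschitz in $h$ with constant $C/(\gamma a^2)$. Since $a$ is arbitrary, the claim follows.

The periodizations $\hat c(h)=\sum_{j\in\mathbb Z}c(h+j\beta)$ are thus uniformly bounded, and they are equicontinuous on compact subsets of $(\R/\beta\mathbb Z)\setminus\{0\}$. The points $(l-l')\alpha$, $1\le l,l'\le k$, become equidistributed on this circle. Hence, uniformly in the path,
\[
  \|u_k\|^2=\frac1{k^2}\sum_{l,l'=1}^k\hat c\bigl((l-l')\alpha\bigr)
  \to\frac1\beta\int_0^\beta\hat c(h)\,dh=\|\bar u\|^2 .
\]
Since $\|u_k-\bar u\|^2=\|u_k\|^2-\|\bar u\|^2$, the proof is complete.
\end{proof}

\end{document}
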